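\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\im}{Im}

\title{Quadratic bounds for the unknotting numbers of cables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The unknotting number of the $(p,q)$-cable of a knot has an elementary upper bound which is quadratic in $p$, whereas the lower bounds from the slice genus and from knot Floer torsion are linear in $p$. We show that the quadratic bound is sharp. For all $p$ and $m$ we give explicit knots of unknotting number $m$ whose $(p,2pm\pm1)$-cables have unknotting number exactly $p^2m$, and whose $(p,1)$-cables, which have genus $p$, have unknotting number at least $p^2m$. A bound quadratic in the winding number holds for every satellite pattern, with a highly twisted companion. The proof uses singular instantons whose holonomy around the knot is small.
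\end{abstract}

\maketitle

\section{Introduction}

A basic question about cabling is what it does to the unknotting number $u$. Write $K_{p,q}$ for the $(p,q)$-cable of a knot $K$, with $p$ the longitudinal winding. Changing a positive crossing of $K$ amounts to changing $p^2$ positive crossings of the cable, and lowers $q$ by $2p$. So if $K$ can be unknotted by changing $m$ positive crossings, then
\begin{equation}\label{eq:upper}
u(K_{p,q})\le p^2m+u(T_{p,q-2pm}).
\end{equation}

The known lower bounds are much smaller. For nontrivial $K$ and $p\geq2$, Scharlemann and Thompson \cite{ST} proved $u(K_{p,q})\ge2$. Hom, Lidman and Park \cite{HLP} proved $u(K_{p,q})\ge p$ using the torsion order of knot Floer homology \cite{AE}, and Chen, Zemke and Zhou \cite{CZZ} extended this approach to L-space satellite operations. Hendricks and Mallick \cite{HM} obtained further bounds from a cabling formula for the involutive concordance invariants. Their bounds pass through the slice genus, which is at most $pg(K)+(p-1)(|q|-1)/2$. The torsion order is less than the bridge index \cite{JMZ}, which is at most $p$ times that of $K$. For fixed $q$, and companions of bounded genus and bridge index, neither method can therefore give more than a multiple of $p$.

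In this article we show that the term $p^2m$ in \eqref{eq:upper} is necessary. Let $c_4^+(K)$ be the least number of positive double points of a smooth, normally immersed disk in $B^4$ bounded by $K$. It is a concordance invariant, and $c_4^+(K)\le u(K)$. For $m,n\ge1$, let $D_{m,n}$ be the double twist knot bounding a plumbing of two unknotted annuli with framings $-m$ and $-n$. It is a two-bridge knot of genus one, and is unknotted by changing $m$ positive crossings. The knots $D_{1,n}$ are twist knots, and $D_{1,1}=T_{2,3}$.

\begin{theorem}\label{thm:exact}
Let $p,m\ge1$, let $q$ be coprime to $p$, and let $K=D_{m,n}$ with $n>m^2p^4$.
\begin{enumerate}
\item If $0<q\le 2pm+1$, then $c_4^+(K_{p,q})=p^2m$.
\item If $q=2pm\pm1$, then $u(K_{p,q})=p^2m=p^2u(K)$.
\end{enumerate}
\end{theorem}

In particular $K_{p,1}$ has genus $p$ and bridge index $2p$, but unknotting number at least $p^2u(K)$. Without any relation between $n$ and $p$, we have the following.

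\begin{theorem}\label{thm:allp}
There is a constant $\delta>0$ such that, for all $n\ge1$ and $p\ge2$, the twist knot $K=D_{1,n}$ satisfies
\[
u(K_{p,1})\ge c_4^+(K_{p,1})\ge\delta\, p\,\min\{p,\sqrt n\}.
\]
\end{theorem}

Thus $\liminf_{p\to\infty}u(K_{p,1})/p$ is unbounded even among two-bridge knots of genus one and unknotting number one.

\begin{remark}
We do not prove quadratic growth for a fixed companion as $p\to\infty$. Also, Hom, Lidman and Park \cite{HLP} ask for a nontrivial $K$ for which $u(K_{2,1})$ is known. We determine $u(K_{2,3})$ for twist knots with enough twists, but for $K_{2,1}$ we obtain only that the value is $4$ or $5$; see Example~\ref{ex:twist}.
\end{remark}

Here is the idea of the proof. Daemi and Scaduto \cite{DS} bound $c_4^+$ using the Chern--Simons invariants of flat connections with traceless meridians. In their argument each positive double point contributes a fixed amount of energy to an instanton. If instead the meridian has holonomy $e^{2\pi i\alpha}$, a double point contributes $4\alpha^2$. Passing to a $p$-cable divides $\alpha$ by $p$ and, for small $\alpha$, preserves the Chern--Simons invariants. This is the source of the factor $p^2$.

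To use this we need irreducible flat connections with very small $\alpha$. We obtain them by replacing the twist region of the companion with a circle that carries a large holonomy. The replacement is realized by a cobordism cut from a weighted projective plane, and costs energy of order $1/n$. All the energies involved are then too small for bubbling, and we conclude by the counting argument of Fintushel--Stern \cite{FS} and Furuta \cite{Fur}, in the spirit of Hedden--Kirk \cite{HK}. We do not use Floer homology groups. Filtered Floer theories with a general holonomy parameter were developed in \cite{Ech,Imo,DISST}, and the Chern--Simons filtration is applied to the signs in an unknotting sequence in \cite{IPT}.

\subsection{Applications to other satellites}
Call $L=K\cup c$ a \emph{twisting link} if $c$ is unknotted and $\lk(K,c)=0$. Let $K_n$ be the result of applying $n$ left-handed full twists to $K$ along $c$. Let $\eta_L(t)$ be the Kojima--Yamasaki function of $L$, a symmetric Laurent polynomial whose definition we recall in Section~\ref{sec:eta}.

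\begin{theorem}\label{thm:general}
Let $L=K\cup c$ be a twisting link, and let $P$ be any pattern, with winding number $w$. For all sufficiently large $n$,
\[
u(P(K_n))\ge c_4^+(P(K_n))\ge\frac{w^2}{4}\max_{|t|=1}\eta_L(t).
\]
\end{theorem}

\begin{corollary}\label{cor:stretch}
For every pattern $P$ of winding number $w$ and every knot $J$, there are infinitely many knots $J'$, each one crossing change away from $J$, such that at least $w^2$ crossing changes are needed to turn $P(J')$ into a knot concordant to $P(J)$.
\end{corollary}

\subsection{Organization}
Section~\ref{sec:background} recalls the $\eta$-function and the gauge theory that we use, and contains three preliminary lemmas. In Section~\ref{sec:proofs} we prove an inequality for twisting links and deduce the results above from it. Section~\ref{sec:examples} contains examples.

\section{Background on twisting links and singular instantons}\label{sec:background}

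We regard $SU(2)$ as the unit quaternions. An element has \emph{angle} $\alpha\in[0,\frac12]$ if it is conjugate to $e^{2\pi i\alpha}$. The angle of a product is at most the sum of the angles of its factors.

\subsection{The $\eta$-function}\label{sec:eta}
Let $L=K\cup c$ be a twisting link. Write $\mu,\lambda$ for the meridian and Seifert longitude of $K$, and $\mu_c$ for the meridian of $c$. Let $V$ be the solid torus exterior of $c$, and let $t$ generate the deck group of its universal cover. Choose a lift $\tilde K$ of $K$, and let $\tilde K'$ be the adjacent lift of $\lambda$. Up to sign, the function of \cite{KY} is
\[
\eta_L(t)=-\sum_{k\in\Z}\lk(\tilde K',t^k\tilde K)\,t^k=\sum_{k\ge1}\lk(\tilde K,t^k\tilde K)\,(2-t^k-t^{-k}).
\]
The second equality holds because $\lk(\lambda,K)=0$. If $P$ has winding number $w$, then each lift of $P(K)$ is homologous to $w$ times a lift of $K$, within a neighborhood of that lift. Also, twisting along $c$ preserves the Seifert framing of $K$. Hence
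\begin{equation}\label{eq:sat}
\eta_{P(K)\cup c}=w^2\eta_L,\qquad P(K)_n=P(K_n).
\end{equation}

Let $X_L$ be the exterior of $L$, and $M_L$ the result of $0$-surgery on $K\subset V$. For $s,\omega\in U(1)$, let $\C_{s,\omega}$ be the rank one local system, on either space, in which $\mu$ acts by $s$ and $\mu_c$ by $\omega$. If $s\neq1$, then $X_L$ is acyclic with these coefficients if and only if $M_L$ is, by Mayer--Vietoris.

\begin{lemma}\label{lem:cocycle}
Let $\omega\ne1$, and let $v\colon\pi_1(X_L)\to\C_{1,\omega}$ be a cocycle with $v(\mu_c)=0$. Then $v(\lambda)=-\eta_L(\omega)v(\mu)$, and $v=0$ if $v(\mu)=0$. If $\eta_L(\omega)\ne0$, then $M_L$ is $\C_{s,\omega}$-acyclic for all $s$ near $1$.
\end{lemma}

\begin{proof}
The first homology of the infinite cyclic cover of $V\setminus K$ is freely generated over $\Z[t^{\pm1}]$ by a lift of $\mu$, and the lift of $\lambda$ is $-\eta_L(t)$ times this generator. The cocycle induces a homomorphism from this group to $\C$ under which $t$ acts by $\omega$. This gives the first two claims.

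Since $\omega\neq1$, every cocycle is cohomologous to one that vanishes on $\mu_c$. So if $\eta_L(\omega)\ne0$, then $H^0$ and $H^1$ of $M_L$ with coefficients in $\C_{1,\omega}$ vanish. As $M_L$ has torus boundary, its Euler characteristic is zero, and $H^2$ vanishes too. Acyclicity is an open condition on $s$.
\end{proof}

\subsection{Singular instantons}
We use singular connections \cite{KM93,KM11} with rational holonomy, which are connections on orbifolds. Suppose that an orbifold has isotropy group $\Z/N$ along a cooriented suborbifold $S$ of codimension two. For $\beta\in\frac1N\Z$, let $\cO(\beta S)$ be the orbifold line bundle with a section that vanishes to order $\beta N$ along $S$ in the orbifold charts, and nowhere else. Its first Chern class is dual to $\beta[S]$.

Given a twisting link and numbers $\alpha=1/N$ and $\gamma=a/\nu$ in $(0,\frac12)$, let $Y$ be $S^3$ with isotropy $\Z/N$ along $K$ and $\Z/\nu$ along $c$. Put $\cL=\cO(\alpha K+\gamma c)$. Flat connections on $\cL\oplus\cL^{-1}$ correspond to representations $\pi_1(X_L)\to SU(2)$ \emph{with angles $(\alpha,\gamma)$}, meaning that $\mu$ and $\mu_c$ are sent to elements of these angles.

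For a connection on a $4$-orbifold, write $\kappa(A)=\frac1{8\pi^2}\int\operatorname{tr}(F_A\wedge F_A)$. When $A$ is anti-self-dual (ASD) this is its energy. We use the following standard facts. For manifolds see \cite{DK} and \cite[Chapters 3--4]{Don}. The proofs carry over to orbifolds by working equivariantly in charts; see \cite{FS,KM93,KM11} and \cite[Section 2]{Imo}.

\begin{itemize}
\item[(G1)] For an orbifold $SU(2)$-bundle over $S^1\times Y$ with the above isotropy, $\kappa\in\Z+2\alpha\Z+2\gamma\Z$. This is the action formula of \cite{KM93}. The same holds, without the term $2\alpha\Z$, if $K$ is omitted.
\item[(G2)] A sequence of ASD connections of bounded energy has a subsequence that converges up to gauge, smoothly on compact sets, away from finitely many points. At each of these points, energy at least $1/|\Gamma|$ is lost, where $\Gamma$ is the isotropy group.
\item[(G3)] Let $\theta$ be a flat connection on $Y$ with $H^1(Y;\operatorname{ad}\theta)=0$. There is $\epsilon>0$ such that ASD connections on $[0,\infty)\times Y$ with limit $\theta$ and energy at most $\epsilon$ converge to $\theta$ exponentially on $[1,\infty)\times Y$, in a suitable gauge and with uniform constants.
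\item[(G4)] On an orbifold with a cylindrical end over $Y$, consider connections asymptotic to such a $\theta$ in a Sobolev norm with small exponential weight. Their quotient by the gauge transformations asymptotic to the identity is a Hilbert manifold. The stabilizer of $\theta$ acts on it, and $F^+$ is an equivariant Fredholm section of a Hilbert bundle over it.
\end{itemize}

Let $\Lambda$ be a Hermitian line bundle over an oriented $4$-orbifold $Z$ with cylindrical ends, with a connection that is flat and acyclic on the ends. Write $\ind(Z,\Lambda)$ for the complex index of $d^*+d^+$ coupled to $\Lambda$. This index is additive under gluing and satisfies excision. It is unchanged by blowing up a smooth point, and by deformations of the connection which stay flat and acyclic on the ends. If $\Lambda$ is flat, Hodge theory gives
\begin{equation}\label{eq:flat}
\ind(Z,\Lambda)=b^1(Z;\Lambda)-b^0(Z;\Lambda)-b^+(Z;\Lambda).
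\end{equation}
When the holonomy around each singular surface is nontrivial, these twisted Betti numbers can be computed on the complement of the singular set.

For the rest of this section, fix integers $n\ge2$ and $0<2a<\nu$. Let $\PP$ be the weighted projective plane with coordinates $[z_0:z_1:z_2]$ of weights $(\nu,1,n\nu)$, and let $\overline\PP$ denote it with the opposite orientation. Its singular set is the sphere $\Sigma=\{z_1=0\}$. The isotropy group is $\Z/\nu$ along $\Sigma$, except at $x_0=[0:0:1]$, where it is $\Z/n\nu$. The bundle $\cO(a)$ is $\cO(\gamma\Sigma)$, where $\gamma=a/\nu$.

\begin{lemma}\label{lem:index}
\begin{enumerate}
\item Let $S$ be an embedded sphere in the smooth part of $Z$, near which $\Lambda$ is trivial, and let $N>2$. Introducing isotropy $\Z/N$ along $S$ and replacing $\Lambda$ by $\Lambda\otimes\cO(\frac2NS)$ increases the index by one.
\item $\ind(\overline\PP,\cO(2a))=0$.
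\end{enumerate}
\end{lemma}

\begin{proof}
(1) By excision we may take $S$ to be a section of a Hirzebruch surface, and $\Lambda$ to be trivial. On a K\"ahler orbifold surface the symbol of $d^*+d^+$ splits into two Dolbeault symbols, and the index for a holomorphic line bundle $\Lambda'$ is $-\chi(\Lambda')-\chi(\Lambda'\otimes\mathcal K_{\rm orb})$. Here $\mathcal K_{\rm orb}=\mathcal K+(1-\frac1N)S$, where $\mathcal K$ is the canonical class of the underlying surface. Euler characteristics are computed by rounding down the coefficient of $S$. So the index changes from $-\chi(\cO)-\chi(\mathcal K)$ to $-\chi(\cO)-\chi(\mathcal K+S)$. The difference is $-\chi(\mathcal K_S)=1$.

(2) With the opposite orientation, the target of $d^*+d^+$ is the bundle of $(1,1)$-forms, and the index is $\chi(\Omega^1_\PP(2a))$. By the Euler sequence this equals
\[
\chi(\cO(2a-\nu))+\chi(\cO(2a-1))+\chi(\cO(2a-n\nu))-\chi(\cO(2a)).
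\]
For $k>-(\nu+1+n\nu)$, the number $\chi(\cO(k))$ counts the monomials of weighted degree $k$. The sum is therefore $0+1+0-1=0$.
\end{proof}

The bound (G2) at $x_0$ tends to zero as $n$ grows, and we need a bound that does not. An oriented chart for $\overline\PP$ at $x_0$ is $\C^2/\Gamma$, where $\Gamma$ is the group of $n\nu$-th roots of unity, acting by $(\zeta,\zeta^{-\nu})$. Write $x$ for the character $\zeta\mapsto\zeta$. The next lemma is in the spirit of Austin's study of invariant instantons \cite{Aus}.

\begin{lemma}\label{lem:bubble}
Let $E\to S^4=\C^2\cup\{\infty\}$ be a $\Gamma$-equivariant $SU(2)$-bundle whose fiber at the origin is $E_0=x^a+x^{-a}$. If $E$ has an invariant ASD connection of charge $d>0$, then $d\ge n-1$. In particular, the energy of the quotient connection is at least $1/(2\nu)$.
\end{lemma}

\begin{proof}
The ADHM construction \cite[Section 3.3]{DK} is natural. It therefore presents $E_0$ as the cohomology of an equivariant complex
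\[
0\to H\to(H\otimes\C^2)\oplus E_\infty\to H\otimes\Lambda^2\C^2\to0,
\]
exact at both ends, where $H$ is a representation of dimension $d$. Put $\ell=n\nu$, and write $E_\infty=x^b+x^{-b}$ with $0\le b\le \ell/2$. In the representation ring $\Z[x]/(x^\ell-1)$ we get $E_0-E_\infty=-(1-x)(1-x^{-\nu})H$, that is,
\[
x^a+x^{-a}-x^b-x^{-b}=(x-2+x^{-1})\,f,\qquad f=(1+x^{-1}+\dots+x^{1-\nu})H.
\]
The coefficients $f_i$ of $f$ are nonnegative and have sum $\nu d$. At least $\nu$ of them are positive. Solving the second-difference equation gives
\[
f_i=e+\max\{a-|i|,0\}-\max\{b-|i|,0\}\qquad(|i|\le \ell/2)
\]
for some integer $e$. Hence $\nu d=e\ell+a^2-b^2$.

If $e\le0$, at most $2a-1<\nu$ coefficients are positive. So $e\ge1$, and if $b\le a$ we get $\nu d\ge \ell$. If $b>a$, then $f_0\ge0$ gives $e\ge b-a$, and
\[
\nu d\ge(b-a)(\ell-a-b)\ge \ell-2a-1\ge \ell-\nu .
\]
In both cases $d\ge n-1$. The energy of the quotient is $d/(n\nu)\ge1/(2\nu)$.
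\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{An inequality for twisting links}

\begin{definition}\label{def:slope}
A representation $\rho$ of $\pi_1(X_L)$ with angles $(\alpha,\gamma)$ has \emph{slope in $[r,R]$} if it is the endpoint $\rho_1$ of a smooth path of representations $\rho_t$, $0\le t\le1$, with the following properties. The angle of $\rho_t(\mu_c)$ is $\gamma$, and
\[
\rho_t(\mu)=\exp(2\pi\alpha_t\xi_t),\qquad\rho_t(\lambda)=\exp(-2\pi b_t\xi_t),\qquad r\alpha_t\le b_t\le R\alpha_t.
\]
Here $\xi_t$ is a smooth path of unit imaginary quaternions, $\alpha_t$ and $b_t$ are smooth real functions, and $\alpha_t$ increases weakly from $0$ to $\alpha$.
\end{definition}

Piecewise smooth paths serve equally well, after reparametrization. Abelian representations have slope in $[0,0]$.

\begin{proposition}\label{prop:key}
Let $L=K\cup c$ be a twisting link. Let $\gamma=a/\nu\in(0,\frac12)$ and $\omega=e^{4\pi i\gamma}$. Let $N$ be a positive multiple of $2\nu$, put $\alpha=1/N$, and let $0<r\le R\le N$. Suppose that:
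\begin{itemize}
\item[(A)] $\eta_L(\omega)>0$, and $M_L$ is $\C_{s,\omega}$-acyclic for all $s=e^{4\pi i\alpha'}$ with $0\le\alpha'\le\alpha$;
\item[(B)] every irreducible representation with angles $(\alpha,\gamma)$ has slope in $[r,R]$.
\end{itemize}
Then for every $n\ge2$,
\[
c_4^+(K_n)\ge\frac r4-\frac{\gamma^2N^2}{4n}.
\]
\end{proposition}

Let $Y$ and $\cL$ be as in Section~\ref{sec:background}, and let $\theta$ be the flat connection on $\cL\oplus\cL^{-1}$ that preserves the splitting. Then $\operatorname{ad}\theta=\R\oplus\cL^2$, so (A) gives $H^1(Y;\operatorname{ad}\theta)=0$. We first bound the energy of instantons on the cylinder. The variation formula in the proof is that of Kirk and Klassen \cite{KK}.

\begin{lemma}\label{lem:gap}
Under the hypotheses of Proposition~\ref{prop:key}, a non-flat ASD connection on $\R\times Y$ with limit $\theta$ at $+\infty$ has energy at least $r\alpha^2$.
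\end{lemma}

\begin{proof}
On each boundary torus of $X_L$ use coordinates $y,z\in\R/\Z$ along the meridian and longitude. Say that a connection on the trivial bundle over $X_L$ is in \emph{normal form} if it equals $2\pi i(\alpha'dy-b\,dz)$ near $\partial N(K)$ and $2\pi i(\gamma\,dy-b'dz)$ near $\partial N(c)$, for some real numbers $\alpha',b,b'$. Let $\mathrm{cs}$ be the integral over $X_L$ of the Chern--Simons form, normalized as $\kappa$ is.

Regard a path $A_t$ in normal form as a connection $\mathbf A$ on $I\times X_L$. In Stokes' theorem the two boundary tori contribute $\varepsilon\int(\alpha'\,db-b\,d\alpha')$ and $\varepsilon'\gamma\int db'$, where the signs $\varepsil,\varepsilon'$ depend only on the orientations. So the function $\Phi=\mathrm{cs}+\varepsilon\alpha'b+\varepsilon'\gamma b'$ satisfies
\begin{equation}\label{eq:stokes}
\Phi(A_1)-\Phi(A_0)=\kappa(\mathbf A)+2\varepsilon\int b\,d\alpha'.
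\end{equation}
If $\alpha'=\alpha$ throughout, the same formulas extend $\mathbf A$ to $I\times Y$, with $F\wedge F=0$ on the added pieces. By (G1), $\Phi$ is then a Chern--Simons functional for $Y$, with values in $\R$ modulo $\Z+2\alpha\Z+2\gamma\Z=2\alpha\Z$.

A path as in Definition~\ref{def:slope} is the holonomy of a path of flat connections in normal form, with $\alpha'=\alpha_t$ and $b=b_t$ up to a common sign. Indeed, diagonalizing the peripheral holonomies trivializes the family of flat bundles near $I\times\partial X_L$. The trivialization extends, since $SU(2)$ is $2$-connected and $H^4(I\times X_L,I\times\partial X_L)=0$. For a path of flat connections, $\kappa(\mathbf A)=0$.

The initial connection $A_0$ has $\alpha'=b=0$, so it extends flatly over $N(K)$. Since $\pi_1(V)=\Z$, any two such connections are gauge equivalent on the orbifold $(S^3,c)$. By (G1) and \eqref{eq:stokes}, the value $\Phi(A_0)$ modulo $\Z+2\gamma\Z$ is thus independent of the path. It follows that every flat connection $B$ on $Y$ satisfies
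\[
\Phi(B)-\Phi(\theta)\equiv\pm2\int b_t\,d\alpha_t\pmod{2\alpha}.
\]
The quantity $2\int b_t\,d\alpha_t$ is zero if $B$ is reducible. Otherwise it lies in $[r\alpha^2,R\alpha^2]$ by (B), and $R\alpha^2\le\alpha$. So every positive number congruent to $\pm(\Phi(B)-\Phi(\theta))$ modulo $2\alpha$ is at least $r\alpha^2$.

Finally, an ASD connection of finite energy converges, along some sequence of times tending to $-\infty$, to a flat connection $B$. Its energy is congruent to $\pm(\Phi(B)-\Phi(\theta))$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $K_n$ bound a normally immersed disk with $k$ positive double points, and put
\[
\kappa_0=4k\alpha^2+\gamma^2/n.
\]
We must show that $\kappa_0\ge r\alpha^2$. Suppose instead that $\kappa_0<r\alpha^2$. Then also $\kappa_0<1/N\le1/(2\nu)$.

\smallskip\noindent\emph{Step 1. The orbifold.}
The space underlying $\PP$ is the weighted projective plane with weights $(1,1,n)$. It is simply connected, it is smooth away from $x_0$, and its second cohomology is generated by the class dual to $n[\Sigma]$. In $\overline\PP$ we have $[\Sigma]^2=-1/n$. The sphere $C=\{z_2=0\}$ has square $-n$, and meets $\Sigma$ transversely in the single point $[1:0:0]$.

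Remove small balls around $[0:1:0]$ and $[1:0:0]$ from $\overline\PP$. The result is a cobordism $W$ from $S^3$ to $S^3$. In it $\Sigma$ becomes a disk, still denoted $\Sigma$, and we identify its boundary with $c$. The sphere $C$ becomes an annulus, with a neighborhood $V\times I$ that is disjoint from $\Sigma$ and ends in the exterior of $c$. Since $C\cdot C=-n$, the product framing that is untwisted at the outgoing end has $n$ left-handed twists at the incoming end. (For $n=1$ this is the usual effect of a $(-1)$-framed $2$-handle.) So $K\times I\subset V\times I$ is a concordance from $K_n$ to $K$.

Blow up all the double points of the immersed disk, and glue the resulting connected sum of $B^4$ with copies of $\overline{\mathbb{CP}}{}^2$ to the incoming end of $W$. We obtain a simply connected, negative definite space in which $K$ and $c$ bound disjoint disks $\Delta$ and $\Sigma$. A negative double point contributes nothing to the homology class of $\Delta$, so $[\Delta]=2(e_1+\dots+e_k)$ for suitably oriented exceptional classes $e_i$.

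Introduce isotropy $\Z/N$ along $\Delta$. This gives an orbifold $Z$ with boundary $Y$, to which we attach a cylindrical end. Extend $\cL$ by $\cO(\alpha\Delta+\gamma\Sigma)$. Then
\begin{equation}\label{eq:c1}
c_1(\cL)=2\alpha(e_1+\dots+e_k)+\tfrac\gamma n\cdot n[\Sigma],\qquad-c_1(\cL)^2=\kappa_0 .
\end{equation}
Let $\mathcal M$ be the space of ASD connections on $\cL\oplus\cL^{-1}$ in the quotient described in (G4). They have energy $\kappa_0$. The circle $U(1)/{\pm1}$ acts on $\mathcal M$, freely away from the reducible connections, which are fixed.

\smallskip\noindent\emph{Step 2. There is exactly one fixed point.}
Since $b^+(Z)=b^1(Z)=0$, the bundle $\cL$ carries an ASD connection asymptotic to the flat one, unique up to gauge. This gives a fixed point $A_{\rm red}$.

Any fixed point preserves a splitting $\cL'\oplus\cL'^{-1}$, where $\cL'$ agrees with $\cL$ at infinity. The isotropy of $\cL'$ then agrees with that of $\cL$ along $\Delta$ and along $\Sigma\setminus x_0$. It also agrees at $x_0$, because $a\not\equiv-a\pmod\nu$. So $\cL'\otimes\cL^{-1}$ comes from the underlying space of $Z$. The exceptional classes and $n[\Sigma]$ form an orthogonal basis for the second cohomology of that space, and all coefficients in \eqref{eq:c1} lie in $[0,\frac12)$. Thus $-c_1(\cL')^2>\kappa_0$ unless $\cL'\cong\cL$, and the fixed point is unique.

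\smallskip\noindent\emph{Step 3. The index.}
The deformation complex at $A_{\rm red}$ splits into a real part and a part coupled to $\cL^2$. The real part is acyclic in the weighted norms, since $Y$ is connected and $b^1(Z)=b^+(Z)=b^1(Y)=0$. We claim that
\begin{equation}\label{eq:one}
\ind(Z,\cL^2)=1.
\end{equation}

Let $U$ be the cobordism obtained by attaching a $0$-framed $2$-handle to $I\times S^3$ along $K$. Extend $\Delta$ over $U$ by $I\times K$ and the core of the handle, forming a sphere $S$, and extend $\Sigma$ by $I\times c$. Extend the isotropy groups accordingly. The complement of the singular set in $U$ is homotopy equivalent to $M_L$. The bundle $\cL^2$ extends as $\cO(2\alpha S+2\gamma\Sigma)$. On $U$ it is flat, with holonomy $\C_{s,\omega}$ for $s=e^{4\pi i\alpha}$, up to orientation conventions. By (A) and \eqref{eq:flat}, $U$ contributes zero to the index. So we may compute on $Z\cup U$.

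On the new end, scale the holonomy around $\mu$ from $s$ to $1$. By (A), this is a deformation through acyclic flat connections. Now apply Lemma~\ref{lem:index}(1) to $S$. Writing $Z'$ and $U'$ for $Z$ and $U$ with the isotropy along $S$ forgotten, we get
\[
\ind(Z,\cL^2)=1+\ind(Z',\cO(2\gamma\Sigma))+\ind(U',\cO(2\gamma\Sigma)).
\]
The orbifold $Z'$ is a blow-up of $\overline\PP$ with a ball around $[1:0:0]$ removed. On that ball the bundle is flat and acyclic, so the second term vanishes by Lemma~\ref{lem:index}(2).

On $U'$ the bundle is flat, and the complement of the singular set is homotopy equivalent to $V\cup_KD^2$. Since $V$ is acyclic for the holonomy $\omega$, the twisted homology is one-dimensional, lies in degree two, and is generated by the $2$-handle. Its intersection form is
\[
\sum_j\lk(\tilde K',t^j\tilde K)\,\omega^j=-\eta_L(\omega)<0 .
\]
By \eqref{eq:flat} the third term vanishes. This proves \eqref{eq:one}.

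\smallskip\noindent\emph{Step 4. The space $\mathcal M$ is compact.}
Consider a sequence in $\mathcal M$. Away from $x_0$ the isotropy groups have order at most $N$, so by (G2) no energy concentrates there.

Suppose that energy concentrates at $x_0$. Lift to the chart, and rescale so that the unit ball contains a fixed positive energy which is below the threshold of Uhlenbeck's theorem. No energy then concentrates at the origin. None concentrates at any other point, as that would cost at least $1/\nu$ in the quotient. So a subsequence converges smoothly on compact sets to a non-flat, $\Gamma$-invariant ASD connection on $\C^2$, with isotropy representation $x^a+x^{-a}$ at the origin. It extends over $S^4$ by removal of singularities. Its quotient has energy at most $\kappa_0<1/(2\nu)$, contradicting Lemma~\ref{lem:bubble}.

It remains to control the end. Let $\epsilon$ be as in (G3). Suppose that, for some $T$ and along a subsequence, the energy on $[T,\infty)\times Y$ is at most $\epsilon$. Then (G2) and (G3) give a subsequence that converges in $\mathcal M$. Otherwise there are times $T_j\to\infty$ such that the $j$th connection has energy exactly $\epsilon$ on $[T_j,\infty)\times Y$. Translate by $T_j$ and pass to a limit, again without bubbling. By (G3) the limit tends to $\theta$ at $+\infty$, and has energy $\epsilon$ on $[0,\infty)\times Y$. Its total energy is at most $\kappa_0<r\alpha^2$, contradicting Lemma~\ref{lem:gap}.

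\smallskip\noindent\emph{Step 5. The count.}
A Fredholm section with compact zero set is proper on some closed neighborhood of that set. So $\mathcal M$ stays compact under small finite-rank perturbations supported in this neighborhood. We use equivariant perturbations that vanish on the reducible connections. Near $A_{\rm red}$, add a complex linear term to make the linearization surjective. By Step 3 its kernel is then $\C$. Away from the reducible connections the action is free, and we perturb in the quotient to achieve transversality.

The perturbed zero set is a closed surface with a circle action which is free except at one isolated fixed point. Its quotient is a compact $1$-manifold with exactly one boundary point. This contradiction proves the proposition.
\end{proof}

\subsection{Twist families}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By \eqref{eq:sat} it suffices to treat the trivial pattern. Fix a rational $\gamma\in(0,\frac12)$ such that $\eta:=\eta_L(\omega)$ is positive, where $\omega=e^{4\pi i\gamma}$. If there is no such $\gamma$, there is nothing to prove. By Lemma~\ref{lem:cocycle}, (A) holds for large $N$.

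Let $\rho_k$ be irreducible representations with angles $(\alpha_k,\gamma)$, where $\alpha_k\to0$ and $\alpha_k>0$. Conjugate so that $\rho_k(\mu_c)=e^{2\pi i\gamma}$. Every limit point of the sequence kills $\mu$, and so factors through $\pi_1(V)$. Hence $\rho_k$ converges to $\chi(g)=e^{2\pi i\gamma\lk(g,c)}$. In particular $\rho_k(\lambda)\to1$, and we may write
\[
\rho_k(\mu)=\exp(2\pi\alpha_k\xi_k),\qquad\rho_k(\lambda)=\exp(-2\pi b_k\xi_k),\qquad b_k\to0 .
\]
We claim that $b_k/\alpha_k\to\eta$.

Write $\rho_k=F_k+G_k\,j$ with $F_k,G_k$ complex valued. Then
\[
G_k(gh)=F_k(g)G_k(h)+G_k(g)\overline{F_k(h)}.
\]
Let $\epsilon_k$ be the maximum of $|G_k|$ on a fixed finite generating set. It is positive, since $\rho_k$ is irreducible. Along a subsequence, $\chi G_k/\epsilon_k$ converges to a nonzero cocycle $v$ with values in $\C_{1,\omega}$, and $v(\mu_c)=0$. By Lemma~\ref{lem:cocycle} we have $v(\mu)\ne0$, and
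\[
-\frac{\sin2\pi b_k}{\sin2\pi\alpha_k}=\frac{G_k(\lambda)}{G_k(\mu)}\longrightarrow\frac{v(\lambda)}{v(\mu)}=-\eta .
\]
This applies to every subsequence, which proves the claim.

Now fix $0<\sigma<\eta$. By the claim, every irreducible representation with angles $(\alpha,\gamma)$ and $\alpha>0$ small has $|b/\alpha-\eta|\le\sigma$. These representations form a semialgebraic set. By Hardt's theorem \cite[Theorem 9.3.2]{BCR}, the function $\cos2\pi\alpha$ on this set is a semialgebraically trivial fibration over some interval $(1-\epsilon,1)$. So, for small $\alpha$, each such representation is the endpoint of a continuous semialgebraic path of them along which the angle of $\mu$ decreases to zero. The path and its axes $\xi$ are bounded and semialgebraic. By Puiseux expansion they extend to angle zero, and are piecewise smooth after reparametrization. Thus (B) holds with $[r,R]=[\eta-\sigma,\eta+\sigma]$ for all large $N$.

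Fix one such $N$ and let $n\to\infty$ in Proposition~\ref{prop:key}. Since $\gamma$ and $\sigma$ were arbitrary, we get $\liminf c_4^+(K_n)\ge\frac14\max\eta_L$. As $c_4^+$ takes integer values, the theorem follows.
\end{proof}

\subsection{Cables of double twist knots}
Let $L_m=K\cup c$ be the following link. The knot $K$ is the numerator closure of a vertical twist of $2m$ positive crossings, and $c$ encircles the two closing strands. Thus $L_1$ is a Whitehead link, and $K_n=D_{m,n}$. Adjacent lifts of $K$ have linking number $m$ and other pairs of lifts are unlinked, so
\begin{equation}\label{eq:etam}
\eta_{L_m}(t)=m(2-t-t^{-1}).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:stretch}]
Apply Theorem~\ref{thm:general}, with the trivial pattern, to the twisting link $\bigl(P(J\#K)\#-P(J)\bigr)\cup c$, where $K\cup c=L_1$. Local knotting does not change the $\eta$-function, which is therefore $w^2(2-t-t^{-1})$ by \eqref{eq:sat}. So we may take $J'=J\#D_{1,n}$ for any large $n$.
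\end{proof}

To make Proposition~\ref{prop:key} effective, we describe the representations of $L_m$.

\begin{lemma}\label{lem:reps}
\begin{enumerate}
\item $M_{L_m}$ is $\C_{s,\omega}$-acyclic for all $s$ and all $\omega\ne1$.
\item If $0<\beta\le1/(8m)$, every irreducible representation of $\pi_1(X_{L_m})$ with angles $(\beta,\frac14)$ has slope in $[4m,4m]$.
\item There is $\epsilon_0\in(0,\frac18]$ with the following property. If $0<\beta\le\epsilon_0$ and $0<\gamma\le\frac14$, every irreducible representation of $\pi_1(X_{L_1})$ with angles $(\beta,\gamma)$ has slope in $[\eta/2,2\eta]$, where $\eta=4\sin^22\pi\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g$ and $g'$ be meridians of the two strands at the top of the twist region, both oriented downward. Put $z=gg'$, and let $h$ be a meridian of $c$. The meridians at the bottom of the twist region are the conjugates of $g$ and $g'$ by $z^m$. The two closing strands give the relations $hg'h^{-1}=g^{-1}$ and $hz^mg'z^{-m}h^{-1}=z^mg^{-1}z^{-m}$. Therefore
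\[
\pi_1(X_{L_m})=\langle g,h\mid[g,l]=1\rangle,\qquad z=gh^{-1}g^{-1}h,\qquad l=z^{-m}hz^mh^{-1}.
\]
The word $l$ is null-homologous, and is obtained by reading along $K$, so it is a Seifert longitude.

(1) A cocycle $v$ with values in $\C_{s,\omega}$ and $v(h)=0$ has $v(z)=(1-\omega^{-1})v(g)$, and hence
\[
v(l)=-m(2-\omega-\omega^{-1})\,v(g).
\]
So $v(l)=0$ forces $v=0$, and acyclicity follows as in Lemma~\ref{lem:cocycle}. Comparing with that lemma and \eqref{eq:etam} also fixes the orientation: we may take $(\mu,\lambda)=(g,l)$.

For (2) and (3), suppose $0<\beta\le1/(8m)$. Send $g$ to $e^{i\varphi}$, where $\varphi=2\pi\beta$, and send $h$ to $h_1+h_2j$, where $h_1,h_2\in\C$. Irreducibility means that $h_2\ne0$. Put $f=|h_1|^2+e^{2i\varphi}|h_2|^2$ and $d=(1-e^{2i\varphi})h_2$. Multiplying out gives
\[
z\mapsto f+\bar h_1d\,j,\qquad hzh^{-1}\mapsto\bar f+h_1d\,j .
\]
Write $\operatorname{Re}f=\cos\psi$ with $\psi\in[0,\pi]$. Then $\sin(\psi/2)=|h_2|\sin\varphi$. So $0<\psi\le2\varphi\le\pi/(2m)$, and $\psi=2\varphi$ only if $h_1=0$. Put
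\[
\tau=\frac{\sin m\psi}{\sin\psi}>0,\qquad A=\cos m\psi-i\tau|h_2|^2\sin2\varphi\ne0 .
\]
Then
\[
l\mapsto(A-\tau\bar h_1d\,j)(A+\tau h_1d\,j)=A^2+\tau^2\bar h_1^2|d|^2+\tau d\,(Ah_1-\bar A\bar h_1)\,j .
\]
So we have a representation if and only if $\im(Ah_1)=0$. In that case $\bar h_1^2=|h_1|^2A/\bar A$, and $l$ is sent to $A/\bar A$.

(2) Here $h_1$ is imaginary, and the equation says that $h_1\cos m\psi=0$. If $\cos m\psi=0$, then $\psi=2\varphi$. So $h_1=0$ in either case. Up to conjugacy the representation is $g\mapsto e^{i\varphi}$, $h\mapsto j$, and it sends $l$ to $e^{-4mi\varphi}$. Letting $\varphi$ decrease to zero gives the required path.

(3) Here $A=\bar f$. Write $h_1=\cos2\pi\gamma+iy$, so that $|h_2|^2=\eta/4-y^2$. Up to conjugacy we may take $h_2>0$. The equation becomes
\[
y=\cos(2\pi\gamma)\,\frac{|h_2|^2\sin2\varphi}{1-2|h_2|^2\sin^2\varphi}.
\]
For $\varphi$ small, independently of $\gamma$, the right side is a contraction of the interval $|y|\le\sin2\pi\gamma$. So there is a unique solution. It is smooth in $\varphi$, including at $\varphi=0$, and $y=O(\varphi\eta)$. Hence $|h_2|^2=\frac\eta4(1+O(\varphi^2))$. Writing $A/\bar A=e^{-2\pi ib}$, we get
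\[
\tan\pi b=\frac{|h_2|^2\sin2\varphi}{1-2|h_2|^2\sin^2\varphi},\qquad\text{so}\qquad b=\eta\beta\,(1+O(\beta^2)).
\]
The implied constants are independent of $\gamma$, which proves (3).
\end{proof}

\begin{lemma}\label{lem:cable}
Let $\gamma=a/\nu\in(0,\frac12)$, and let $N$ be a positive multiple of $2\nu$. Suppose that every irreducible representation of $\pi_1(X_{L_m})$ with angles $(\beta,\gamma)$ and $0<\beta\le p/N$ has slope in $[r,R]$, where $0<r\le R$. If $0<q<pr$ and $2p^2R\le N$, then for $n\ge2$,
\[
c_4^+\bigl((D_{m,n})_{p,q}\bigr)\ge\frac{p^2r}4-\frac{\gamma^2N^2}{4n}.
\]
\end{lemma}

\begin{proof}
We apply Proposition~\ref{prop:key} to $L'=K_{p,q}\cup c$, where $K\cup c=L_m$. We have $X_{L'}=X_{L_m}\cup Q$, where $Q$ is the cable space. The regular fiber $\lambda^p\mu^q$ is central in $\pi_1(Q)$; here $\mu$ and $\lambda$ refer to $K$. Write $\mu',\lambda'$ for the meridian and longitude of the cable. The group $H_1(Q)$ is freely generated by $\mu'$ and $\lambda$, with $\mu=p\mu'$ and $\lambda'=p\lambda$.

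We first check (A). By \eqref{eq:sat} and \eqref{eq:etam}, $\eta_{L'}(\omega)>0$, so Lemma~\ref{lem:cocycle} covers $s=1$. Let $s=e^{4\pi i\alpha'}$ with $0<\alpha'\le1/N$. Since $2pq<N$, both $s^p$ and $s^{pq}$ differ from $1$. So the torus $X_{L_m}\cap Q$ is acyclic, and $X_{L_m}$ is acyclic by Lemma~\ref{lem:reps}(1). The space $Q$ is acyclic because it is aspherical and a central element acts by $s^{pq}\ne1$. Now apply Mayer--Vietoris.

We next check (B). Let $\rho$ be irreducible with angles $(1/N,\gamma)$. Since $\mu$ is a product of $p$ conjugates of $\mu'$, the angle $\beta$ of $\rho(\mu)$ is at most $p/N$. We claim that $\rho$ is abelian on $Q$.

If $\beta=0$, then $\rho|_{X_{L_m}}$ factors through $\pi_1(V)$, so $\rho(\lambda)=1$. The quotient of $\pi_1(Q)$ by $\mu$ and $\lambda$ is cyclic, which gives the claim. If $\beta>0$, write $\rho(\mu)=\exp(2\pi\beta\xi)$. Then
\[
\rho(\lambda^p\mu^q)=\exp\bigl(2\pi(q-pr')\beta\,\xi\bigr),
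\]
where $r'=0$ if $\rho|_{X_{L_m}}$ is abelian, and $r'\in[r,R]$ otherwise. In both cases $0<|q-pr'|\beta<p^2R/N\le\frac12$. So the image of $\pi_1(Q)$ centralizes an element other than $\pm1$, and is abelian.

It follows that $\beta=p/N$. Also, $\rho|_{X_{L_m}}$ is irreducible, since otherwise all of $\rho$ would commute with $\rho(\mu)$. Take a path for $\rho|_{X_{L_m}}$ as in Definition~\ref{def:slope}, with parameters $(\beta_t,b_t,\xi_t)$. Extend it over $Q$ by the abelian representations that send $\mu'$ to $\exp(2\pi\beta_t\xi_t/p)$. The extended path ends at $\rho$, and has parameters $(\beta_t/p,\,pb_t,\,\xi_t)$. So $\rho$ has slope in $[p^2r,p^2R]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Take $\gamma=\frac14$, $r=R=4m$ and $N=8mp^2$. By Lemmas~\ref{lem:reps}(2) and~\ref{lem:cable}, for $0<q<4pm$ we have
\[
c_4^+(K_{p,q})\ge p^2m-\frac{m^2p^4}n>p^2m-1 .
\]
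Conversely, changing $p^2m$ positive crossings turns $K_{p,q}$ into $T_{p,q-2pm}$. If $q\le2pm+1$, this is the unknot or a negative torus knot, so it can be unknotted by changing only negative crossings. This proves (1). If $q=2pm\pm1$, it is the unknot, so $u(K_{p,q})=p^2m$. The case $p=1$ gives $u(K)=m$, which completes the proof of (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:allp}]
With $\epsilon_0$ as in Lemma~\ref{lem:reps}(3), put $C_1=2+1/\epsilon_0$ and $C_2=640\,C_1^2$. If $n<C_2$, it is enough to note that $c_4^+(K_{p,1})\ge\tau(K_{p,1})=p$, by \cite{OS,Hom}. So assume that $n\ge C_2$.

Let $\nu$ be the least integer with $\nu\ge4$ and $\nu^4\ge C_2p^2/n$. Put $\gamma=1/\nu$, $\eta=4\sin^2(2\pi/\nu)$ and $X=p^2\eta$. Then
\[
64p^2/\nu^2\le X\le160p^2/\nu^2,\qquad\nu^2\le\max\bigl\{16,\,2p\sqrt{C_2/n}\bigr\}.
\]
It follows that $X\ge4p\min\{p,8\sqrt{n/C_2}\}\ge8p$, and that $\nu\le2p\le X$.

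Let $N$ be the least multiple of $2\nu$ greater than $X/\epsilon_0$. Then $8X<N\le C_1X$ and $p/N<\epsilon_0$. So Lemma~\ref{lem:cable} applies with $m=q=1$ and $[r,R]=[\eta/2,2\eta]$, because $pr=X/(2p)>1$ and $2p^2R=4X<N$. It gives
\[
c_4^+(K_{p,1})\ge\frac X8-\frac{C_1^2X^2}{4\nu^2n}\ge X\Bigl(\frac18-\frac{40\,C_1^2\,p^2}{\nu^4n}\Bigr)\ge\frac X{16}\ge\frac p4\min\bigl\{p,\,8\sqrt{n/C_2}\bigr\}.\qedhere
\]
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}\label{ex:twist}
Let $K=D_{1,n}$ with $n\ge17$. By Theorem~\ref{thm:exact} and \eqref{eq:upper},
\[
u(K_{2,3})=4,\qquad4\le u(K_{2,1})\le5 .
\]
These cables have genus $3$ and $2$ respectively. On the other hand, $u((T_{2,3})_{2,1})\le3$ by \cite{HLP}. For $n$ odd, $K$ and $T_{2,3}$ have the same unknotting number, genus, bridge index, signature, Arf invariant and $\tau$-invariant. So no formula for $u(K_{p,q})$ can depend on the companion only through these invariants.

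For $n>10^4$, the cable $K_{10,1}$ has unknotting number at least $100$, while its genus is $10$ and its torsion order is less than $20$. More generally, for $p\ge2$ the value in Theorem~\ref{thm:exact}(2) exceeds the genus of the cable, except when $m=1$ and $q=2p+1$.
\end{example}

\begin{example}
The bound also applies to topologically slice knots. Write $L_m=y\cup c$. Plumb a $0$-framed annulus along $y$ to an annulus whose core links $c$ once, obtaining a genus one surface $F\subset V$. We can choose the second annulus so that the Seifert matrix is $\left(\begin{smallmatrix}*&1\\0&0\end{smallmatrix}\right)$. Let $J=\partial F$.

In the infinite cyclic cover of $F$, a lift of $J$ is homologous to $\pm t^k(t-1)\tilde y$ for some $k$. Hence $\eta_{J\cup c}=m(2-t-t^{-1})^2$, which has maximum $16m$ on the unit circle. Twisting along $c$ changes only the starred entry of the Seifert matrix. So every $J_n$, and every cable $(J_n)_{p,1}$, has Alexander polynomial one, and is topologically slice by Freedman's theorem \cite{FQ}. Theorem~\ref{thm:general} nevertheless gives
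\[
u\bigl((J_n)_{p,1}\bigr)\ge c_4^+\bigl((J_n)_{p,1}\bigr)\ge4mp^2
\]
for all sufficiently large $n$, although these cables have genus at most $p$.
\end{example}

\end{document}
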